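# On polyhedral complexes with everywhere nonnegative curvature in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polyhedral space has nonnegative curvature if the total angle around each face of codimension two is at most $2\pi$. We prove that a compact $n$-dimensional space of this kind, with holonomy group of order at most $g$, can be triangulated by at most $C(n,g)$ Euclidean simplices, whatever its volume and diameter. Consequently, in each dimension only finitely many closed manifolds can be built from cubes with at most four cubes around each face of codimension two. The singular sets of these complexes have finitely many topological types, and the number of complexes with at most $N$ cubes is polynomially bounded in $N$. With no assumption on the holonomy, we also prove that a nonnegatively curved complex made from a finite list of polytopes has a bounded number of singular strata.

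*Keywords:* combinatorial curvature, polyhedral space, cubulation, holonomy, local-global

*MSC:* Primary 52B70, 53C23; Secondary 05C10, 05C30, 57Q15

## Introduction

Let $X$ be a complex obtained by gluing convex Euclidean $n$-polytopes along their facets. For every *ridge* $F$, that is a face of codimension two, let $\theta(F)$ be the sum of the dihedral angles at $F$. The *curvature* of $F$ is $K(F)=1-\theta(F)/2\pi$. When $n=2$ and the cells are regular polygons, this is the combinatorial curvature of a graph on a surface.

In dimension two the sign of the curvature forces strong finiteness properties. DeVos and Mohar [8] proved that, apart from prisms and antiprisms, only finitely many planar graphs of minimum degree at least three have positive curvature everywhere. Ghidelli [11] showed that these graphs have at most 208 vertices and that their faces have at most 41 sides. If zero curvature is allowed, the graphs become arbitrarily large, but the set of curved vertices remains under control [6, 14]. Thurston [21] organized the nonnegatively curved triangulations of the sphere into finitely many families with integer parameters. Their number grows only polynomially, and the same holds for quadrangulations [9].

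Two facts lie behind these results. The Gauss–Bonnet formula limits the number of cone points, and a surface with few cone points has a small triangulation. Neither argument is available for $n\ge3$. There is no fixed budget of curvature to be shared among the ridges, and the singular set can be complicated even when it is a single circle.

Several partial results are known. Cheeger [4] restricted the homology of nonnegatively curved polyhedral manifolds, and Trout [22] bounded the diameter of positively curved equilateral triangulations. In dimension three such manifolds can be smoothed [15], but this leaves infinitely many possible topologies. Sharpe [20] studied the three-dimensional version of Thurston's setting, classified the singular vertices and bounded their number. For Alexandrov spaces, Li and Naber [16] bounded the measure of the quantitative singular sets, and Fujioka [10] bounded the number of extremal subsets. The latter result concerns cone angles up to $\pi$, so it does not see a ridge surrounded by three cubes.

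The purpose of this article is to prove finiteness in every dimension. We show that a compact nonnegatively curved polyhedral space, with holonomy of bounded order, has a geometric triangulation of bounded size. The hypothesis holds for surfaces made of regular polygons with boundedly many sides, for the spaces of Thurston and Sharpe, and for all cubical manifolds of nonnegative curvature. For flat manifolds the resulting finiteness is part of Bieberbach's theory [1].

We deduce that the nonnegatively curved cubulations of closed $n$-manifolds have finitely many topological types, singular set included, and that their number grows polynomially. To our knowledge these statements are new already for $n=3$. We also extend the bound on the number of curved vertices to all dimensions and to arbitrary finite lists of cells. We do not attempt to find sharp constants.

In Sections 1 and 2 we fix notation and collect some lemmas. In Section 3 we state the results and outline the strategy. The proofs occupy Sections 4 to 10. Section 11 contains examples which show the role of the hypotheses.

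## 1. Notation for polyhedral spaces and regions

### 1.1. Curvature, strata and holonomy

A *polyhedral space* of dimension $n$ is a connected, locally finite complex of convex Euclidean polytopes, complete in its length metric. We require that every face lies in an $n$-cell, that every $(n-1)$-face lies in exactly two, and that the faces of codimension at least two have connected links.

**Throughout the article, polyhedral spaces satisfy $K\ge0$ at every ridge.** Equivalently, they have nonnegative curvature in the sense of Alexandrov [3]. In particular their shortest paths do not branch, and they obey Toponogov's theorem, Bishop's inequality and the splitting theorem [2, Chapter 10].

A small ball around a point $x$ is isometric to a ball around the apex of the tangent cone $T_x$. By the splitting theorem,
$$T_x=\mathbb R^k\times C_x,$$
where the cone $C_x$ contains no line. The point $x$ is *regular* if $k=n$, and *singular* otherwise. In the second case $\dim C_x\ge2$, and the unit sphere $\Sigma_x$ of $C_x$ is connected, of diameter less than $\pi$.

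The *strata* are the connected components of the sets on which $k$ is constant. Near $x$ they are the products of $\mathbb R^k$ with the strata of $C_x$, and the value of $k$ is strictly larger outside $\mathbb R^k\times\{\text{apex}\}$.

We write $U^\circ$ for the set of regular points of an open set $U$. It is a flat manifold. The *holonomy group* of a connected open set $U$ is the subgroup of $O(n)$ given by parallel transport along the loops in $U^\circ$.

### 1.2. Regions

A *region* is a connected length space, not necessarily complete, that is locally isometric to polyhedral spaces of dimension $n$. The previous definitions apply to regions. A *$g$-region* is a region whose holonomy group has order at most $g$. Connected open subsets and connected covering spaces of a $g$-region, with their length metrics, are $g$-regions.

We write $|xy|$ for the distance, $B(p,r)$ and $\bar B(p,r)$ for open and closed balls, and $\tilde\angle(xpy)$ for the angle at $p$ in the Euclidean triangle with sides $|px|,|py|,|xy|$. A ball is *safe* if its closure is compact. We say that $B(x,r)$ is *nested* in $B(p,R)$ if $|px|+r\le R$.

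Whenever we compare distances in a region, all the points involved are understood to lie in $B(p,R/10)$ for some safe ball $B(p,R)$. This guarantees that they can be joined by shortest paths.

### 1.3. Other definitions

**Definition 1.1.** A *flat simplex* is the image of a Euclidean simplex under a distance-preserving map.

**Definition 1.2.** Let $0<\varepsilon\le\pi/2$. A polyhedral space is *$\varepsilon$-sharp* if $\operatorname{diam}\Sigma_x\le\pi-\varepsilon$ for every singular point $x$.

**Definition 1.3.** A *nonnegatively curved cubulation* is a complex of unit $n$-cubes whose underlying space is a closed connected manifold, with at most four cubes around each ridge.

In Sections 6 to 9, the letter $C$ denotes constants depending only on $n$ and $g$, and "bounded" means bounded by such a constant. The symbol $\tau(\delta)$ denotes functions, depending only on $n$ and $g$, that tend to $0$ with $\delta$. Both may change from line to line.

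## 2. Comparison and preliminary lemmas

### 2.1. Comparison in a region

A *segment* is a unit speed straight path in the regular part. It need not be a shortest path. A *geodesic* is a unit speed shortest path whose interior points are regular.

**Lemma 2.1.**

1. *A shortest path with a regular endpoint is a geodesic.*
2. *For every point $q$ and every segment $\sigma$, the function $|q\,\sigma(t)|^2-t^2$ is concave.*
3. *If $\gamma,\sigma$ are geodesics from $p$, then $\tilde\angle(\gamma(s)\,p\,\sigma(t))$ is nonincreasing in $s$ and $t$, and is at most the angle between $\gamma$ and $\sigma$.*
4. *There is $m(\theta)=m(n,\theta)$ such that at most $m(\theta)$ points can have pairwise comparison angles $\ge\theta$ at a point $p$. A ball of radius $r$ is covered by $C(n,\lambda)$ balls of radius $\lambda r$ centered in it.*

*Proof.* At an interior point, a shortest path gives a line in the tangent cone, so it runs along the factor $\mathbb R^k$. Its interior therefore lies in one stratum, which proves (1).

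For (2) we may assume by continuity that $q$ is regular. A geodesic from $q$ to $\sigma(t)$ has a flat neighborhood. Hence, near $\sigma(t)$, the distance from $q$ is at most a Euclidean distance function, with equality at $\sigma(t)$. This gives (2), and (3) is the monotonicity of the difference quotients of a concave function.

For (4), perturb $p$ so that it is regular, and assign to each $x$ a vector $v\in T_p=\mathbb R^n$ such that $\exp_p(v)=x$ and $|v|=|px|$. By (3) this map does not decrease distances or comparison angles at $p$. Now use the packing bounds in $\mathbb R^n$. ∎

By (1), a path with regular endpoints can be replaced by a nearby polygonal path in the regular part, of at most slightly greater length. In particular $U^\circ$ is connected whenever $U$ is.

### 2.2. Parallel fields

A *parallel field* on $U$ is a parallel vector field on $U^\circ$. An *affine function* is a continuous function on $U$ whose gradient is a parallel field.

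**Lemma 2.2.** *Near every point $x$, a parallel field is a constant vector in the factor $\mathbb R^k$ of $T_x$.*

*Proof.* We use induction on $\dim C_x$. If the assertion fails, then after subtracting the component in $\mathbb R^k$ we obtain a unit parallel field $V$ on $C_x$. Let $z$ be the position vector and $f=\langle V,z\rangle$. Then $\nabla f=V$, so $f$ is 1-Lipschitz, and $|z|^2-f^2$ is constant along the flow of $V$.

By induction this flow is defined away from the apex. A flow line on which $|z|^2-f^2>0$ is therefore defined for all times. Since $f$ grows along it at unit rate, it is a line in $C_x$, a contradiction. ∎

Thus the flow $\Phi_s$ of a parallel field consists of local isometries, and the field is locally the gradient of an affine function. The components of a level set of a nonconstant affine function on a $g$-region are $g$-regions of dimension $n-1$.

The bound on the holonomy will be used only through the next lemma.

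**Lemma 2.3.** *Let $H\subset O(n)$ have order at most $g$, and be generated by elements that move a vector $v$ by at most $\epsilon$. Then $H$ fixes a vector within $g\epsilon$ of $v$.*

*Proof.* Every element of $H$ is a product of at most $g$ generators. Take the average of the orbit of $v$. ∎

We will also use the following standard fact. If every point of a manifold can be joined to the base point by a path of length at most $\ell$, then the loops of length at most $3\ell$ generate the fundamental group.

### 2.3. Strained points

The following is a variant of the strainers of [3]. A point $y$ is *$(\delta,R)$-strained* by $z,z'$ if
$$|yz|\ge R,\qquad |yz'|\ge R,\qquad |yz|+|yz'|-|zz'|\le\delta R .$$
Here $\delta$ is small, and it may always be increased. For a regular point $x\in B(y,\delta R)$, let $\xi(x)$ and $\xi'(x)$ be the initial directions of any geodesics from $x$ to $z$ and to $z'$. Let $b(x)=|xz'|$.

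**Lemma 2.4.** *We have $|\xi+\xi'|\le C\sqrt\delta$. Along a segment $\sigma$ in $B(y,\delta R)$ of length at most $\delta R$, the function $\langle\xi,\sigma'\rangle$ is constant up to $\tau(\delta)$, and is within $\tau(\delta)$ of $(b\circ\sigma)'$ almost everywhere.*

*Proof.* The first assertion follows from Lemma 2.1(3) and
$$1+\cos\tilde\angle(zxz')\le\bigl(|xz|+|xz'|-|zz'|\bigr)\Bigl(\frac1{|xz|}+\frac1{|xz'|}\Bigr)\le12\delta. \tag{2.1}$$
By Lemma 2.1(2), the distances from $z$ and $z'$ have second derivative at most $2/R$ along $\sigma$. Their first derivatives are $-\langle\xi,\sigma'\rangle$ and $-\langle\xi',\sigma'\rangle$, which are opposite up to $C\sqrt\delta$. So each of them is both almost nonincreasing and almost nondecreasing. ∎

## 3. The main theorem and outline of the proof

Our goal is the following result.

**Theorem 3.1.** *A compact polyhedral space of dimension $n$, with nonnegative curvature and holonomy group of order at most $g$, has a triangulation by at most $C(n,g)$ flat simplices.*

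The tangent cone is constant along each open simplex of such a triangulation. There are finitely many simplicial complexes of bounded size, and finitely many ways of labelling their simplices with the values of $k$. Hence we obtain a corollary.

**Corollary 3.2.** *For given $n$ and $g$, the spaces of Theorem 3.1 fall into finitely many classes up to homeomorphisms that carry strata to strata.*

For cubes we can also count the complexes themselves.

**Theorem 3.3.** *Let $n\ge2$. The nonnegatively curved cubulations of dimension $n$ realize only finitely many pairs (manifold, singular set) up to homeomorphism. Up to isomorphism, at most $N^{C(n)}$ of them have $N\geq 2$ cubes or fewer.*

The next theorem needs neither compactness nor finite holonomy.

**Theorem 3.4.** *An $\varepsilon$-sharp polyhedral space of dimension $n$ with nonnegative curvature has at most $C(n,\varepsilon)$ strata.*

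**Corollary 3.5.** *Let $\mathcal S$ be a finite set of convex $n$-polytopes, $n\ge2$. A nonnegatively curved polyhedral space whose cells are copies of members of $\mathcal S$ has at most $C(\mathcal S)$ strata. If $K>0$ at every ridge, then the complex is finite, with at most $C(\mathcal S)$ vertices.*

For $n\ge3$, the set $\mathcal S$ may consist of all regular $n$-polytopes with unit edges.

Theorem 3.1 will follow from a local statement, which we prove by induction on the dimension.

**Proposition 3.6.** *For all $n,g$ there are $\kappa_n>0$ and $N_n$ such that, for every safe ball $B(p,R)$ in an $n$-dimensional $g$-region, the ball $B(p,\kappa_nR)$ is covered by at most $N_n$ flat simplices.*

In Section 4 we cover a ball by boundedly many points and *beams*, which are thin conical neighborhoods of geodesics. This already gives Theorem 3.4. In Sections 6 and 7 we show that a strained ball in a $g$-region splits off a line exactly. In Section 8 we deduce that a whole beam embeds in a product $\mathbb R\times Z$, and we apply the inductive hypothesis to $Z$. In Section 9 we turn the resulting cover into a triangulation.

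### 3.1. Some remarks on the method

The discharging method of [8, 11] redistributes a fixed total amount of curvature. Here the scarce resource is instead the number of well-separated directions at a point. This idea comes from Gromov's bound on Betti numbers [13], and Section 4 is close in spirit to the coverings used in [10, 16, 23]. The passage to a covering space in Section 7 is modelled on the argument of Cheeger and Gromoll [5].

Arguments of this kind usually bound homological quantities, but not topological types. Finite holonomy supplies what is missing, by turning approximate splittings into exact ones. It is also essential that our simplices preserve distances. Two embedded flat triangles in a torus may cross arbitrarily many times, whereas distance-preserving ones cannot.

## 4. Beams and necks

Fix $0<\theta<1/10$ and put $M=m(\theta/2)$. If $\gamma$ is a geodesic from $p$ of length at least $20r$, the *$\theta$-beam* of radius $r$ along $\gamma$ is
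$$\bigl\{y:\ 0<|py|<r,\ \ |y\,\gamma(|py|)|\le\theta|py|\bigr\}.$$
A *$\theta$-neck* is an annulus $B(p,r)\setminus\bar B(p,\rho)$, with $0\le\rho<r$, that is covered by at most $M$ $\theta$-beams of radius $r$ issuing from $p$.

**Lemma 4.1.** *There are $\kappa>0$ and $N$, depending only on $n$ and $\theta$, with the following property. Let $B_0=B(p_0,R)$ be a safe ball in a region, and let $c$ be a nonnegative, monotone, subadditive function of sets. Suppose that $c(\{p\})\le A$ for all $p\in B_0$, and that*
$$c(B(p,r))\le c(\bar B(p,\rho))+A$$
*for every $\theta$-neck with $B(p,1000r)$ nested in $B_0$. Then $c(B(p_0,\kappa R))\le NA$.*

*Proof.* Let $\theta_j=\theta-j\theta/(2M+2)$. We say that a pair $(q,s)$ *has rank $j$* if there are $j$ regular points at distance $s$ from $q$ with pairwise comparison angles $\ge\theta_j$ at $q$. By Lemma 2.1(3), this property persists when $s$ decreases. Every pair has rank $0$, and no pair has rank $M+1$.

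Choose $\lambda\le1/1000$ so small that moving $q$ by $5\lambda s$ changes these angles by less than $\theta/(2M+2)$. We prove by downward induction on $j$ that
$$c(B(q,\lambda s))\le N_jA \tag{4.1}$$
whenever $(q,s)$ has rank $j$ and $B(q,100s)$ is nested in $B_0$. The case $j=0$ gives the lemma, with $\kappa=\lambda/100$.

Let $x_1,\dots,x_j$ witness the rank, and put $r=10\lambda s$. For each $p\in B(q,5\lambda s)$ choose geodesics $\gamma_i^p$ from $p$ to $x_i$. Let $\rho(p)$ be the supremum of $|px|$ over the regular points $x\in B(p,r)$ that lie in none of the corresponding beams, or $0$ if there is no such point. Since regular points are dense, the beams cover $B(p,r)\setminus\bar B(p,\rho(p))$.

If $x\neq p$ is such a point and $t=|px|$, then $x,\gamma_1^p(t),\dots,\gamma_j^p(t)$ show that $(p,t)$ has rank $j+1$. Hence $(p,t)$ has rank $j+1$ for every $0<t<\rho(p)$.

If $\rho>\lambda s$ throughout $B(q,\lambda s)$, we cover this ball by boundedly many balls $B(p,\lambda^2s)$ and apply the inductive hypothesis. Otherwise take $p_1\in B(q,\lambda s)$ with $\rho(p_1)\le\lambda s$. As long as possible, choose $p_{i+1}\in\bar B(p_i,\rho(p_i))$ with $\rho(p_{i+1})<\rho(p_i)/2$. All these balls lie in $B(q,4\lambda s)$. We have two cases.

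**Case the sequence stops at a point $p$.** We have $B(q,\lambda s)\subset B(p,r)$, and $B(p,r)\setminus\bar B(p,\rho(p))$ is a neck. If $\rho(p)=0$, we get $c(B(q,\lambda s))\le2A$. If $\rho(p)>0$, then $(p',\rho(p)/3)$ has rank $j+1$ for every $p'\in\bar B(p,\rho(p))$. Boundedly many balls $B(p',\lambda\rho(p)/3)$ cover $\bar B(p,\rho(p))$, and (4.1) follows by induction.

**Case the sequence is infinite.** It converges to a point $p$, and $\rho(p_i)\to0$. Along a subsequence the chosen geodesics converge to geodesics from $p$ to $x_1,\dots,x_j$. Their beams cover $B(p,r)\setminus\{p\}$, so again $c(B(q,\lambda s))\le2A$. ∎

## 5. There are boundedly many strata

*Proof of Theorem 3.4.* Let $c(E)$ be the number of strata whose closure meets $E$. We first show that, if $\theta$ is small in terms of $\varepsilon$, then $c(B(p,r))=c(\bar B(p,\rho))$ for every $\theta$-neck.

Suppose not. Then for some stratum $S$, a point $y\in\bar S$ nearest to $p$ lies in the neck, and hence in a beam along some geodesic $\gamma$. Put $t=|py|$. Then $|y\,\gamma(2t)|\le(1+\theta)t$, so as in (2.1)
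$$\tilde\angle(p\,y\,\gamma(2t))\ge\pi-10\sqrt\theta .$$

On the other hand, near $y$ the set $\bar S$ contains the factor $\mathbb R^k$ of $T_y$. By the first variation formula, a shortest path from $y$ to $p$ is orthogonal to $\mathbb R^k$. Thus $y$ is singular, and the direction of this path lies in $\Sigma_y$. It makes an angle at most $\pi-\varepsilon$ with every direction at $y$. This contradicts Toponogov's theorem when $10\sqrt\theta<\varepsilon$.

Next we bound $c(\{p\})$, which is at most the number of strata of $C_p$. We use induction on $\dim C_p$. The cone $C_p$ is $\varepsilon$-sharp, and all its strata except the apex meet the unit sphere. At every point $x$ other than the apex we have $\dim C_x<\dim C_p$. So Lemma 4.1 applies in $C_p$ to the balls $B(x,1/2)$ with $|x|=1$. Boundedly many balls $B(x,\kappa/2)$ cover the unit sphere, which completes the induction.

Lemma 4.1 now bounds $c$ on every ball of the given space, independently of the radius. ∎

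*Proof of Corollary 3.5.* The solid angles of the members of $\mathcal S$ are bounded below. By Bishop's inequality, boundedly many cells meet at any point. So there are finitely many possible tangent cones, and the space is $\varepsilon$-sharp for some $\varepsilon=\varepsilon(\mathcal S)$.

Suppose that $K>0$ everywhere, and let $v$ be a vertex. A parallel field near $v$ is tangent to all the ridges through $v$, by Lemma 2.2. In any one cell these ridges have no common tangent direction, so the field vanishes. Hence every vertex is a stratum. ∎

## 6. Splitting a strained ball: part 1

In this section $y$ is a point of a $g$-region that is $(\delta,R)$-strained, and $\xi,b$ are as in Section 2.3.

**Lemma 6.1.** *Let $V$ be a unit parallel field on a ball $B(x,10r)$ nested in $B(y,\delta R)$. Then $\langle V,\xi\rangle$ is constant up to $\tau(\delta)$ on $B(x,r)^\circ$.*

*Proof.* Let $\sigma$ be a geodesic between $x_1,x_2\in B(x,r)^\circ$, and put $x_i'=\Phi_r(x_i)$. The map $(s,t)\mapsto\Phi_s(\sigma(t))$, for $0\le s\le r$, takes values in the regular part and is affine in flat charts. Its two diagonals are straight paths of length at most $3r$ with a common midpoint. Applying Lemma 2.4 to both, we get
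$$|b(x_1)+b(x_2')-b(x_2)-b(x_1')|\le\tau(\delta)r .$$
By the same lemma, $b(x_i')-b(x_i)$ is within $\tau(\delta)r$ of $r\langle V,\xi\rangle(x_i)$. ∎

**Proposition 6.2.** *There is a unit parallel field $V$ on $B(y,\delta R)$ with $|V-\xi|\le\tau(\delta)$.*

*Proof.* Let $a(x,r)$ be the dimension of the space of parallel fields on $B(x,r)$, and let $K_d=10\cdot40^{\,n-d}$. We prove the following by downward induction on $d$.

> $(P_d)$ If $B(x,K_dr)$ is nested in $B(y,\delta R)$ and $a(x,K_dr)\ge d$, then $B(x,r)$ carries a unit parallel field within $\tau(\delta)$ of $\xi$.

The proposition is $(P_0)$, applied with $K_0\delta$ in place of $\delta$. For $d=n$, take the parallel field that equals $\xi$ at one point and use Lemma 6.1.

Let $d<n$ and $\rho_0=K_{d+1}r$. By $(P_{d+1})$ we may assume that $a(x,\rho_0)=a(x,40\rho_0)=d$. Call a connected open set $U\subset B(x,4\rho_0)$ *tight* if its space of parallel fields has dimension $d$. All the parallel fields on a tight set extend to $B(x,40\rho_0)$.

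We claim that there are a tight set $U$, a number $0<\rho\le\rho_0$, and loops in $U^\circ$ with a common base point, such that:

- the loops have length at most $10\rho$ and generate the holonomy group of $U$;
- $a(x',\rho/10)>d$ at every point $x'$ of these loops.

Start from the tight ball $B(x,\rho_0)$. Whenever the current tight ball, of radius $\rho$, contains a point $x'$ such that $B(x',\rho/10)$ is tight, pass to this smaller ball. All the balls of this descent lie in $B(x,2\rho_0)$. We have two cases.

**Case the descent stops.** Take for $U$ the last ball, and for $\rho$ its radius.

**Case the descent is infinite.** The centers converge to a point $x_\infty$. A small conical neighborhood $U$ of $x_\infty$ contains tight balls, so it is tight. By Lemma 2.2 we have $T_{x_\infty}=\mathbb R^d\times C_{x_\infty}$.

Take $\rho$ much smaller than the radius of $U$, and let $S$ be the sphere of radius $\rho$ in $\{0\}\times C_{x_\infty}$. The set $U^\circ$ deformation retracts onto the regular part of $S$, which has intrinsic diameter at most $\pi\rho$. So loops in $S$ of length at most $10\rho$ generate the holonomy of $U$. If no ball $B(x',\rho/10)$ with $x'\in S$ is tight, the claim holds.

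Otherwise, restart the descent from such a ball. It now stays in a compact set where every tangent cone splits off more than $d$ lines. It therefore cannot be infinite, and the first case applies. This proves the claim.

By $(P_{d+1})$, each of our loops can be cut into boundedly many arcs, along each of which parallel transport preserves $\xi$ up to $\tau(\delta)$. So the holonomy of each loop moves $\xi$ by at most $\tau(\delta)$. By Lemma 2.3 there is a unit parallel field on $U$ within $\tau(\delta)$ of $\xi$ at the base point. It extends to $B(x,40\rho_0)$, and by Lemma 6.1 it is within $\tau(\delta)$ of $\xi$ on all of $B(x,4\rho_0)^\circ$. ∎

## 7. Splitting a strained ball: part 2

The field of Proposition 6.2 need not be a gradient. On a thin cylinder, for example, its flow lines may be helices. We now correct this.

**Proposition 7.1.** *If $y$ is a regular $(\delta,R)$-strained point of a $g$-region, there is an affine function $u$ on $B(y,\delta R)$ with $|\nabla u|=1$ and $|\nabla u-\xi|\le\tau(\delta)$.*

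*Proof.* Let $\theta=\theta(n,g)$ be a small constant, fixed at the end of the proof, and let $L=200\cdot4^{m(\theta)}/\theta$. There is $\rho=L^j\delta R$, with $0\le j\le n$, such that $B(y,\rho)$ and $U=B(y,L\rho)$ have the same space $\mathfrak a$ of parallel fields. We identify $\mathfrak a$ with a subspace of $T_y$. Proposition 6.2, applied with $L^{n+1}\delta$, gives $V\in\mathfrak a$ within $\tau(\delta)$ of $\xi$ on $U^\circ$.

For a loop $c$ in $U$, define its *period* $P(c)\in\mathfrak a$ by
$$\langle P(c),W\rangle=\int_c\langle W,c'\rangle\qquad(W\in\mathfrak a).$$
By Lemma 2.2 this defines a homomorphism on $\pi_1(U)$. Let $\tilde U$ be the covering space associated with its kernel, and let $\tilde y$ be a lift of $y$. The deck group is the abelian group of periods. For a period $\lambda$ put $\|\lambda\|=|\tilde y\ \lambda\tilde y|$, and keep $|\lambda|$ for the Euclidean norm. The ball $B(\tilde y,L\rho/2)$ is safe.

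Let $D$ be the group of periods of the loops in $B(y,\rho)^\circ$. It is generated by the periods $\mu$ of the loops at $y$ of length at most $3\rho$, and these satisfy $|\mu|\le\|\mu\|\le3\rho$. We will show that
$$\lambda\in D,\quad|\lambda|\le9n\rho\qquad\Longrightarrow\qquad\|\lambda\|\le L\rho/100. \tag{7.1}$$

Assume this for the moment. Let $\Lambda$ be the linear span of $D$, and $V_\Lambda$ the orthogonal projection of $V$ on $\Lambda$. Every point of $\Lambda$ is within $3n\rho$ of $D$. Hence there is $\lambda\in D$ with $|\lambda|\le9n\rho$ and $\langle V,\lambda\rangle\ge3n\rho|V_\Lambda|$.

By (7.1), $\lambda$ is the period of a straight loop at $y$ of length at most $L\rho/100$. The total increment of $b$ along this loop is zero, so Lemma 2.4 gives $|\langle V,\lambda\rangle|\le\tau(\delta)L\rho$. Therefore $|V_\Lambda|\le\tau(\delta)$. The field $V-V_\Lambda$ integrates to zero along every loop in $B(y,\rho)^\circ$, and after normalization it is the gradient of the required function.

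It remains to prove (7.1). Suppose it fails for $\lambda$, and write $\lambda$ as a sum of generators. The Steinitz lemma [12] says that vectors in $\mathbb R^n$ of norm at most $h$ and with sum zero can be ordered so that all partial sums have norm at most $nh$. We apply it to the summands together with $-\lambda$, and rotate the order cyclically so that $-\lambda$ comes last. Then all partial sums have Euclidean norm at most $C\rho$.

Along these partial sums, $\|\cdot\|$ changes by at most $3\rho$ at each step. So we can select partial sums $\lambda_0,\dots,\lambda_{m(\theta)}$ with
$$4^i\rho/\theta\le\|\lambda_i\|\le4^i\rho/\theta+3\rho .$$
By Lemma 2.1(4), two points $\lambda_i\tilde y$ and $\lambda_j\tilde y$, with $i<j$, have comparison angle less than $\theta$ at $\tilde y$. Then $\lambda_i\tilde y$ is $(\theta,R')$-strained by $\lambda_j\tilde y$ and $\tilde y$, where $R'=\|\lambda_i\|\ge\rho/\theta$. Applying the deck transformation $-\lambda_i$, we see that $\tilde y$ is $(\theta,R')$-strained by
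$$w=(\lambda_j-\lambda_i)\tilde y\qquad\text{and}\qquad w'=(-\lambda_i)\tilde y .$$
Let $\zeta$ be the field of directions to $w$.

Consider a loop at $y$ in $B(y,\rho)^\circ$ of length at most $3\rho$, with period $\mu$. By Proposition 6.2 in $\tilde U$, applied with $4\theta$, parallel transport along its lift takes $\zeta(\tilde y)$ to within $\tau(\theta)$ of $\zeta(\mu\tilde y)$.

Since the deck group is abelian, $|w\ \mu w|=\|\mu\|\le3\rho$. So $\mu\tilde y$ is $(C\theta,R'/2)$-strained both by $w,w'$ and by $\mu w,w'$. By Lemma 2.4, the directions from $\mu\tilde y$ to $w$ and to $\mu w$ differ by at most $\tau(\theta)$. These directions are $\zeta(\mu\tilde y)$ and $\mu_*\zeta(\tilde y)$. Hence the holonomy of the loop moves $\zeta(\tilde y)$, viewed as a vector in $T_y$, by at most $\tau(\theta)$.

By Lemma 2.3, the unit vector $\zeta(\tilde y)$ is within $\tau(\theta)$ of $\mathfrak a$. However, the geodesic from $\tilde y$ to $w$ projects to a straight loop with period $\lambda_j-\lambda_i$. So the projection of $\zeta(\tilde y)$ on $\mathfrak a$ has norm
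$$\frac{|\lambda_j-\lambda_i|}{\|\lambda_j-\lambda_i\|}\le\frac{C\rho}{R'}\le C\theta .$$
This is a contradiction if $\theta$ is small enough. ∎

## 8. Analysis of a beam

**Proposition 8.1.** *Let $n\ge2$ and assume Proposition 3.6 in dimension $n-1$. There is $\theta=\theta(n,g)>0$ such that, in an $n$-dimensional $g$-region, every $\theta$-beam of radius $r$ from a point $p$ with $B(p,1000r)$ safe is covered by boundedly many flat simplices.*

The proof occupies this section. Let $\gamma$ be the geodesic of the beam, let $T=2r$, and define
$$W_\eta=\bigcup_{0<t\le T}B(\gamma(t),\eta t).$$
The *tilt* of a unit parallel field $V$ along $\gamma$ is the constant $|V-\gamma'|$.

Suppose that $V$ is defined on $W_\eta$ and has tilt at most $\alpha\le\eta/3$. If $|x\,\gamma(t)|\le\eta t/3$, then
$$|\Phi_s(x)\ \gamma(t+s)|\le|x\,\gamma(t)|+\alpha s\qquad(0\le s\le T-t). \tag{8.1}$$
Indeed, the flow preserves the lengths of paths, and $\Phi_h(\gamma(t))$ is within $\alpha h$ of $\gamma(t+h)$ for small $h$. So the left side has upper derivative at most $\alpha$, and this bound keeps the relevant paths inside $W_\eta$.

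### 8.1. An affine function along the whole beam

Every point $\gamma(t)$ with $0<t\le T$ is $(\delta,t)$-strained by $\gamma(10T)$ and $p$, for every $\delta>0$.

A loop in $W_\eta^\circ$ is homotopic to a product of loops, each contained in a single ball $B(\gamma(t),5\eta t)$ and joined to the base point along $\gamma$. To see this, cut it into short arcs and join the division points to $\gamma$. By Proposition 6.2, the holonomy of each factor moves $\gamma'$ by at most $\tau(\eta)$. By Lemma 2.3, $W_\eta$ carries a unit parallel field of tilt at most $\tau(\eta)$. By Proposition 7.1, the ball $B(\gamma(T),\eta T)$ carries an affine function whose gradient is a unit field of tilt at most $\tau(\eta)$.

We need the tilt to be much smaller than the width. Fix a function $\tau$ valid for the last two statements, and a small constant $c=c(n,g)$. Choose small constants $\eta_0>\dots>\eta_{2n+1}$ such that
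$$\alpha_j:=\max\{\eta_{j+1},\tau(\eta_{j+1})\}\le c\,\eta_j^3 ,$$
and put $\theta=\eta_{2n+1}$.

Consider the space of parallel fields on $W_{\eta_j}$ and the space of gradients of affine functions on $B(\gamma(T),\eta_jT)$. Their dimensions are nondecreasing in $j$ and at most $n$. So for some $j$, neither changes from $j$ to $j+1$. Put $\alpha=\alpha_j$ and $\eta=\eta_j/10$. We obtain a unit parallel field on $W_{10\eta}$ and an affine function $u$ with unit gradient on $B(\gamma(T),10\eta T)$, both of tilt at most $\alpha$.

Move each $x\in W_\eta$ along this parallel field for the time $T-|px|$. By (8.1), this is a homotopy inside $W_{10\eta}$ that ends in $B(\gamma(T),10\eta T)$. It fixes $\gamma(T)$ and preserves regular points. Hence the germ of $u$ at $\gamma(T)$ is unchanged by continuation along any loop in $W_\eta^\circ$, and it extends to an affine function on $W_\eta$.

From now on $V=\nabla u$, and $\Phi$ is its flow. After adding a constant, $u(\gamma(t))=at$ with $1-\alpha\le a\le1$. We have $\theta\le\alpha\le1000c\,\eta^3$.

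### 8.2. The product structure

Let $Z$ be the component of $\{u=aT\}\subset W_\eta$ through $\gamma(T)$, with its length metric. It is a $g$-region of dimension $n-1$, in which the ball of radius $\eta T/2$ around $\gamma(T)$ is safe. By (8.1) and Lemma 2.2,
$$F:W_{\eta/3}\to\mathbb R\times Z,\qquad F(x)=\bigl(u(x),\ \Phi_{aT-u(x)}(x)\bigr)$$
is a well-defined injective local isometry.

The second coordinate of $F(\gamma(t))$ moves with speed at most $\alpha$, so it converges to a point $o\in Z$ as $t\to0$. Define the cones
$$K_\beta=\{(s,w)\in\mathbb R\times Z:\ 0<s\le aT,\ |ow|\le\beta s\}.$$
Every path from $F(\gamma(t))$ of length less than $\eta t/3$ lifts to $B(\gamma(t),\eta t/3)$. Hence the image of $F$ contains $K_{\eta/10}$. Moreover, $F$ maps our beam into the interior of $K_{3\alpha}\cap\{s\le3T/4\}$.

If $c$ is small, the inductive hypothesis covers the ball $B(o,4\alpha T)\subset Z$ by boundedly many flat simplices $Q$. We discard those of dimension less than $n-1$, which are nowhere dense. Let $w_0\in Q$ be a point nearest to $o$. Since $Q$ preserves distances,
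$$|ow|\le|ow_0|+|w-w_0|\le3|ow|\qquad(w\in Q).$$
Using the maximum norm in Euclidean coordinates on $Q$, define
$$\hat Q=\{(s,w)\in[0,3T/4]\times Q:\ |ow_0|+|w-w_0|_\infty\le9\alpha s\}.$$

This is a convex polytope with boundedly many facets. It contains the part of $K_{3\alpha}\cap\{s\le3T/4\}$ that lies over $Q$, and it is contained in $K_{9\sqrt n\alpha}\cup\{(0,o)\}$. So $F^{-1}$ is defined on $\hat Q$, with $(0,o)\mapsto p$, and the sets $F^{-1}(\hat Q)$ cover the beam. There is $\alpha'=C\alpha$, with $C\geq 1$ depending only on $n$, such that all their points satisfy
$$\bigl||px|-u(x)\bigr|\le\alpha'|px|,\qquad|x\ \gamma(|px|)|\le\alpha'|px|. \tag{8.2}$$

### 8.3. Cutting into distance-preserving pieces

A shortest path between two points of $F^{-1}(\hat Q)$ may leave $W_{\eta/3}$. We prevent this by cutting $\hat Q$ at boundedly many levels.

For a geodesic $\sigma$ from $p$, let $e_\sigma(t)=|\sigma(t)\gamma(t)|/t$. This function is nonincreasing by Lemma 2.1(3). Put $t_0=T$. Given $t_i>0$, let $t_{i+1}$ be the supremum of those $t$ for which some geodesic $\sigma$ from $p$, of length $\ell\in[t,t_i]$, satisfies
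$$e_\sigma(\ell)\le\alpha'\qquad\text{and}\qquad e_\sigma(t)\ge3\alpha'.$$
If there is no such $t$, put $t_{i+1}=0$ and stop.

The function $te_\sigma(t)$ is 2-Lipschitz, so these conditions force $\ell\ge(1+\alpha'/2)t$. Hence, if $t_{i+1}>0$, there is a geodesic $\sigma_i$ of length $\ell_i\in(t_{i+1},t_i]$ with $e_{\sigma_i}(\ell_i)\le\alpha'$ and $e_{\sigma_i}(t_{i+1})\ge2\alpha'$. For $i<j$ we get $|\sigma_i(\ell_j)\sigma_j(\ell_j)|\ge\alpha'\ell_j$. By Lemma 2.1(3) and (4), the construction stops after at most $m(\alpha')+1$ steps.

Cut each $\hat Q$ at the levels $s=t_i/2$ and $s=2t_i$, and keep the $n$-dimensional pieces. Their images still cover the beam. Let $x_1,x_2$ be images of interior points of the same piece, so that they are regular. Put $t=|px_1|$ and $\ell=|px_2|$, and assume $t\le\ell$. We claim that
$$|px_1|+|x_1x_2|-|px_2|\le6\alpha't. \tag{8.3}$$
There are two cases.

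**Case the piece lies between $t_i/2$ and $2t_i$.** Then $\ell\le5t$, and (8.3) follows from (8.2).

**Case the piece lies between $2t_{i+1}$ and $t_i/2$.** Then $t_{i+1}<t\le\ell\le t_i$. A geodesic $\sigma$ from $p$ to $x_2$ has $e_\sigma(\ell)\le\alpha'$, and so $e_\sigma(t)<3\alpha'$. Thus $|x_1\sigma(t)|\le4\alpha't$, which gives (8.3).

We now show that a geodesic from $x_1$ to $x_2$ stays in $W_{\eta/3}$. Put $h=\eta t/10$. The assertion is clear if $|x_1x_2|\le h$, so assume otherwise.

The flow line from $x_1$ to $x_3=\Phi_h(x_1)$ is a shortest path, because $u$ has unit gradient on $B(x_1,2h)$. By (8.1) and (8.2), $|px_3|\ge t+h-2\alpha't$. Together with (8.3), this shows that $x_1$ is $(60\alpha'/\eta,h)$-strained both by $x_2,p$ and by $x_3,p$. By Lemma 2.4, the geodesic to $x_2$ makes with $V$ an angle at most $C\sqrt{\alpha/\eta}$. This is at most $\eta/100$ if $c$ is small.

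The angle with $V$ is constant as long as the geodesic is in $W_{\eta/3}$. Meanwhile $u$ increases along it, and stays below $aT$ by (8.2) and (8.3). So the image of the geodesic under $F$ remains in the compact set $K_{\eta/10}\cap\{s\ge u(x_1)\}$. The geodesic therefore never leaves $W_{\eta/3}$.

It follows that $|x_1x_2|\ge|F(x_1)F(x_2)|$. The straight path inside the piece gives the reverse inequality. By continuity, $F^{-1}$ preserves distances on each piece. There are boundedly many pieces, each with boundedly many facets. Triangulating them proves Proposition 8.1. ∎

## 9. Triangulation and conclusion

*Proof of Proposition 3.6.* For $n\le1$ the statement is clear. For $n\ge2$, take $\theta$ from Proposition 8.1, and let $c(E)$ be the least number of flat simplices that cover $E$. This function is monotone and subadditive, it equals $1$ on points, and it is bounded on the necks considered in Lemma 4.1. That lemma completes the induction. ∎

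**Lemma 9.1.** *The intersection of two flat simplices in a polyhedral space is a union of at most $4^{n+1}$ convex polytopes. Each has at most $2n+2$ facets, and the two linear structures agree on it.*

*Proof.* Let $G,G'$ be relatively open faces of the two simplices, and suppose that $E=G\cap G'$ is nonempty. The straight path in $G$ between two points of $E$ extends beyond its ends as a shortest path. Since shortest paths do not branch, it is the only shortest path between these points. So it coincides with the straight path in $G'$.

Thus $E$ is convex in both faces, and the transition map is the restriction of an isometry $\psi:A\to A'$ between its two affine hulls. Let $x\in A\cap G$ satisfy $\psi(x)\in G'$. The straight paths from a relatively interior point of $E$ to $x$ and to $\psi(x)$ have the same length and share an initial piece, so they coincide. Hence $E=\{x\in A\cap G:\psi(x)\in G'\}$, and $\bar E$ is a polytope with at most $2n+2$ facets. ∎

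*Proof of Theorem 3.1.* By Proposition 3.6, with $R$ large, the space is a union of boundedly many flat simplices $\Delta_1,\Delta_2,\dots$. Suppose that $X_{i-1}=\Delta_1\cup\dots\cup\Delta_{i-1}$ has been triangulated by boundedly many flat simplices.

By Lemma 9.1, we can subdivide this triangulation so that $X_{i-1}\cap\Delta_i$ becomes a subcomplex whose simplices are also linear in $\Delta_i$. Cut $\Delta_i$ along hyperplanes defining these simplices, and take the barycentric subdivision. This induces a subdivision of $X_{i-1}\cap\Delta_i$, which we extend to $X_{i-1}$ by coning. The result is a triangulation of $X_{i-1}\cup\Delta_i$.

These are the standard subdivision operations [18, Chapter 2]. In each of them the number of simplices produced is bounded in terms of $n$ and the numbers of simplices, polytopes and facets given. After boundedly many steps we obtain the theorem. ∎

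## 10. Counting cubulations

*Proof of Theorem 3.3.* Let $\Gamma$ be the symmetry group of the standard tiling of $\mathbb R^n$ by unit cubes, and let $X$ be a nonnegatively curved cubulation. Every ridge through a regular point lies in four cubes. Moreover, removing the faces of codimension at least three from a Euclidean ball leaves it simply connected. So $X^\circ$ has an atlas that sends cubes to standard cubes, with transition maps in $\Gamma$. The holonomy group has order at most $2^nn!$, and the first assertion follows from Corollary 3.2.

Suppose that $X$ has at most $N$ cubes, so that its diameter is at most $\sqrt nN$. Take a triangulation as in Theorem 3.1. Develop each $n$-simplex into $\mathbb R^n$ by a chart of the atlas, chosen so that the image meets $[0,1]^n$. We record:

1. the abstract simplicial complex and its singular subcomplex;
2. for each pair of adjacent $n$-simplices, the element of $\Gamma$ that relates their charts;
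3. the vertices of the developed simplices, up to an error of $1/20$.

The first item has boundedly many values. The others consist of boundedly many integers of size $O(N)$. So there are at most $N^{C(n)}$ records, and it suffices to show that the record determines $X$.

Let $X$ and $X'$ have the same record, and let $h:X\to X'$ be the simplicial homeomorphism. By (1) it maps $X^\circ$ onto $X'^\circ$. By (2), the developing maps $\operatorname{dev}$ and $\operatorname{dev}'$ on the universal covers of the regular parts have the same monodromy in $\Gamma$. By (3), a lift $\tilde h$ of $h$ satisfies
$$|\operatorname{dev}'\circ\tilde h-\operatorname{dev}|\le1/10 .$$

Let $x$ be the center of a lifted cube of $X$. Then $\tilde h(x)$ lies in a lifted open cube of $X'$ that develops onto the same standard cube. This assigns to each cube of $X$ an isometry onto a cube of $X'$, independent of the lift.

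Now consider the straight path between the centers of two adjacent cubes. Its image under $\tilde h$ develops into the interior of the union of the two corresponding standard cubes. Hence our isometries respect the gluings along facets. Since $X'$ is connected through its facets, every cube of $X'$ is attained. By symmetry, $X$ and $X'$ have the same number of cubes, so the assignment is an isomorphism. ∎

## 11. Examples and the role of the hypotheses

**Polynomial growth does occur.** The lattice $\mathbb Z^n$ has at least $cN^n$ sublattices of index at most $N$. Only $O(N^{n-1})$ of them contain a nonzero vector of $[-2,2]^n$. The others define flat cubulations of the torus, with at most $2^nn!$ lattices in each isomorphism class. So the exponent in Theorem 3.3 is at least $n$.

There are also large simply connected examples. Let $Q_1,Q_2$ be discs obtained by cutting the surfaces of two integer boxes in half along lattice planes parallel to a face. Then $\partial(Q_1\times Q_2)$ is a nonnegatively curved cubulation of $S^3$. It has no singular vertex, and its singular set is a link of eight circles. Any number of layers of cubes can be inserted along the torus $\partial Q_1\times\partial Q_2$, so after rescaling these spheres collapse to an interval.

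**Four cubes cannot be replaced by five.** Cooper and Thurston [7] showed that every closed orientable 3-manifold can be built from cubes with three, four or five cubes around each edge.

**The constants must depend on $g$ and $\varepsilon$.** The surface of the prism over a regular $m$-gon has $2m$ singular points. Its holonomy group has order $m$, and it is $\varepsilon$-sharp only for $\varepsilon\le\pi/m$. These are the exceptional graphs already met in [8, 11].

**Sharpness does not suffice in Theorem 3.1.** Every hyperbolic two-bridge knot is the singular set of a Euclidean cone metric on $S^3$ with cone angle in $[2\pi/3,\pi)$ [17]. These spaces are $\pi/2$-sharp and have two strata, yet they realize infinitely many knot types [19]. Thus, from dimension three on, a bound on the number of strata does not bound the size of a triangulation.

We do not know whether Corollary 3.2 holds, without any assumption on the holonomy, for the compact complexes built from an arbitrary finite set of cells.
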